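\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\riem}{Rm}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\TT}{\mathbb T}

\begin{document}
\title{Failure of a priori diameter bounds for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the diameter of a compact Ricci flow up to its first singular time. In dimension three Perelman's bounded diameter conjecture is now a theorem, with a bound that depends only on the elapsed time and on coarse bounds for the initial metric.

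We show that no such estimate exists in any dimension $n\geq5$. There is a metric on $\Sp^3\times\TT^{n-3}$ with arbitrarily small smooth perturbations whose Ricci flows reach their first singular time with arbitrarily large diameter. There is also a smoothly convergent sequence of initial metrics whose flows are smooth on a common time interval, and whose diameters at a fixed time tend to infinity. These flows develop a long spiral tentacle as they pass close to a degenerate neckpinch. We prove that they stay smooth by means of splitting maps whose Hessians are almost constant multiples of the Ricci tensor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

As a compact Ricci flow approaches a singularity, parts of the manifold become very thin. It is much less clear whether they can also become very long. In dimension three Perelman \cite[\S13.2]{P1} expected the horns that form at the singular time to have finite diameter. In his work on splitting maps, Gianniotis \cite[Question 1.1]{G1} asks in every dimension whether the diameter stays bounded, and whether the time slices converge.

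In dimension three the answers are now known. Topping \cite{Top} reduced the diameter bound to an integral bound for the scalar curvature. The diameter bound was then proved by Gianniotis \cite{G2} for Type I flows and by Fang--Li \cite{FL} in general. Li \cite{Li} proved Gromov--Hausdorff convergence at the singular time. He also obtained the diameter bound as an \emph{a priori} estimate \cite[Theorem 1.4]{Li}: once the curvature and the injectivity radius of the initial metric are normalized, it depends only on the elapsed time and on the initial diameter.

In higher dimensions, Bamler--Zhang \cite{BZ} control distances under a scalar curvature bound. Convergence of the time slices is known for the K\"ahler--Ricci flow, see Li--Zhang \cite{LZ} and Jian--Song \cite{JS}. For general flows, the theory of Bamler \cite{B1,B3} gives many estimates that depend only on a lower bound for the entropy, but no upper bound for distances at later times. This leads to the a priori form of the diameter problem.

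\begin{question}\label{q}
Consider Ricci flows on a closed manifold whose initial metrics range over a compact set in the $C^\infty$ topology. Are their diameters uniformly bounded on bounded time intervals, for as long as the flows are smooth?
\end{question}

In this paper we show that the answer is no in every dimension $n\geq 5$.

\subsection{Results and main ideas}
We write $T_g$ for the first singular time of the Ricci flow $g(t)$ with $g(0)=g$.

\begin{theorem}\label{thm:A}
Let $n\geq5$ and $M=\Sp^3\times\TT^{n-3}$. There are a smooth metric $g_\infty$ on $M$, of positive scalar curvature, and a time $T>0$ with the following property. For every $D<+\infty$, every $C^\infty$ neighbourhood of $g_\infty$ contains a metric $g$ such that $T<T_g<T+1$ and
$$\diam_{g(t)}(M)\geq D\qquad\text{for every }t\in[T,T_g).$$
In particular, $g\mapsto\liminf_{t\to T_g}\diam_{g(t)}(M)$ is unbounded in every neighbourhood of $g_\infty$.
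\end{theorem}

The diameter can also become large when no singularity is imminent.

\begin{theorem}\label{thm:B}
With $M$, $g_\infty$ and $T$ as in Theorem \ref{thm:A}, there are $T'>T$ and metrics $g_i\to g_\infty$ in $C^\infty$ whose Ricci flows are all smooth on $[0,T']$ and satisfy
$$\diam_{g_i(T)}(M)\longrightarrow+\infty.$$
\end{theorem}

So the diameter is not controlled by the time together with bounds for the initial diameter, injectivity radius, entropy, curvature and all derivatives of the curvature. The flows of Theorem \ref{thm:B} are uniformly non-collapsed, yet their slices at the interior time $T$ have no Gromov--Hausdorff convergent subsequence.

We do not construct a single flow with unbounded diameter, and that form of \cite[Question 1.1]{G1} is not settled here. Theorem \ref{thm:A} shows that a bound for each individual flow, if it holds, cannot be locally uniform in the initial metric. Our construction says nothing about dimension four, or about flows with a uniform Type I bound.

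The examples are warped products $g_B+\psi^2g_{\Sp^2}$ over a three dimensional base. The function $\Theta=t+\psi^2/2$ is the time at which a fibre would disappear if it shrank like a round cylinder. When $\Theta$ varies slowly, the manifold at time $t$ should look like a thin sphere bundle over $\{\Theta>t\}$, closed up along the boundary by Bryant solitons. We call this moving boundary a \emph{front}. Singularities should occur only at critical points of $\Theta$. A path in the manifold has to stay over $\{\Theta>t\}$, and this set may be a maze.

To draw an arbitrarily fine maze with bounded initial data, we perturb a flow on which $\Theta$ is constant along a torus. The flow on $\Sp^2\times\TT^3$ will not do, since a perturbation pinches at the minimum of $\Theta$ before any front appears. We use instead the product of $\TT^2$ with a degenerate neckpinch on $\Sp^3$ of large odd order $m$. There $\Theta\approx\omega x^m$, and a front arrives from $x<0$. A perturbation of size $w^{m-1}$ changes this to
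$$\Theta\approx w^mP(x/w,y),\qquad P(X,y)=\omega X^m+a(y)X+b(y),\qquad y\in\TT^2.$$
We can choose $a,b$ so that $P$ has no critical points, while $\{P>0\}$ contains a corridor that spirals many times in the torus directions. Lengths in these directions do not shrink as $w\to0$.

The main difficulty is to prove that the front stays smooth. Its curvature is far beyond the range in which the flow is a perturbation of the product, and there is no Hamilton--Ivey estimate in dimension five. Near each point we evolve three Euclidean coordinates $y^a$ by the heat equation, which gives a splitting map in the sense of \cite{G1,B3}. This map degenerates at the front, but it does so in a precise way:
$$\hess y^a\approx c^a\ric,\qquad\langle\nabla y^a,\nabla y^b\rangle\approx\delta^{ab}-c^ac^bR,$$
where $c$ is the initial gradient of $\Theta$. These relations bound the curvature by $C|c|^{-2}$. They also force every blow up limit to be a cylinder, or a steady soliton times $\RR^2$.

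Several ingredients come from earlier work. Degenerate neckpinches of every order were constructed by Angenent--Isenberg--Knopf \cite{AIK} with Wa\.zewski's method. We need estimates in a different form, and derive them by the same method. The comparison of solutions of the Lichnerowicz heat equation with the curvature goes back to Anderson--Chow \cite{AC} and Brendle \cite{Br}, and our Lemma \ref{lem:BK} adapts the semi-local maximum principle of Bamler--Kleiner \cite{BK}. The relation between a dominant linear mode and the Bryant soliton is established for ancient flows by Bamler--Lai \cite{BL}. For the mean curvature flow, Sz\'ekelyhidi \cite{Sz} uses the linear mode to perturb degenerate neckpinches, and the idea that tilting time in an extra direction removes singularities underlies Ilmanen's elliptic regularization \cite{Il}.

\subsection{Structure of the paper}
In Section \ref{sec:prelim} we collect known facts and prove two maximum principles. In Section \ref{sec:neck} we construct the degenerate neckpinch and two solutions of its linearized equation. In Section \ref{sec:front} we study splitting maps along a front. In Section \ref{sec:perturb} we construct the perturbed flows. In Section \ref{sec:spiral} we choose $P$ and prove Theorems \ref{thm:A} and \ref{thm:B}.

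\section{Preliminaries}\label{sec:prelim}

We write $\Box=\partial_t-\Delta$, and $B(p,t,\rho)$ for a ball of the metric $g(t)$. The parabolic neighbourhood of $(p,t)$ of size $\rho$ is $B(p,t,\rho)\times[t-\rho^2,t]$, and a worldline is a curve $t\mapsto(p,t)$. We freely use Shi's estimates and interior parabolic estimates, including their versions up to an initial time at which the relevant derivatives are bounded.

\subsection{The heat equation}
Let $(M^n,g(t))$ be a compact Ricci flow. If $\Box v=0$ then $\Box|\nabla v|^2=-2|\hess v|^2$, so the Lipschitz constant of $v$ does not increase. If $v$ is a $1$-Lipschitz solution on a parabolic neighbourhood of $(p,t)$ of size $\rho$ on which $|\riem|\leq\rho^{-2}$, then
\begin{equation}\label{eq:bern}
|\partial_tv|+|\hess v|\leq C\rho^{-1}\qquad\text{at }(p,t).
\end{equation}

We denote by $\phi_{q,t_1}$ the solution of the heat equation that equals $d_{g(t_1)}(q,\cdot)$ at time $t_1$. By \cite[Proposition 3.12]{B1}, every $(p,t)$ with $t\geq t_1$ has an $H_n$-center $q$ at time $t_1$. We call it simply a \emph{center}. It satisfies
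\begin{equation}\label{eq:center}
\phi_{q,t_1}(p,t)\leq C(n)\sqrt{t-t_1}.
\end{equation}
By the maximum principle, $|v(p,t)-v(q,t_1)|\leq C(n)\sqrt{t-t_1}$ for every $1$-Lipschitz solution $v$.

We also use pseudolocality \cite[\S10.3]{P1}, \cite{Lu}. If $|\riem|\leq\rho^{-2}$ on $B(p,t_1,\rho)$ and this ball has volume at least $v_0\rho^n$, then $|\riem|\leq(c\rho)^{-2}$ on $B(p,t_1,c\rho)\times[t_1,t_1+c^2\rho^2]$ for as long as the flow exists, where $c=c(n,v_0)>0$.

\subsection{Canonical points and the Lichnerowicz equation}
The Ricci tensor, and the Hessian of any solution of the heat equation, solve
\begin{equation}\label{eq:lich}
\partial_tH=\Delta_LH.
\end{equation}
Every solution satisfies $\Box|H|^2=-2|\nabla H|^2+4\riem(H,H)$, where $\riem(g,g)=R$. Anderson--Chow \cite{AC} proved that in dimension three
\begin{equation}\label{eq:AC}
R\,\riem(H,H)\leq|\ric|^2|H|^2 .
\end{equation}
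The same inequality follows on the product of a three-manifold with a flat factor. If \eqref{eq:AC} holds and $R>0$, then $f=|H|^2/R^2$ satisfies $\Box f\leq2\langle\nabla\log R,\nabla f\rangle$. On a compact flow of this kind, a solution of $\partial_tH=\Delta_LH+Q$ therefore obeys
\begin{equation}\label{eq:AC2}
\max\frac{|H|}{R}(\cdot,t)\leq\max\frac{|H|}{R}(\cdot,t_1)+\int_{t_1}^t\max\frac{|Q|}{R}(\cdot,t')\,dt'.
\end{equation}

By \cite[\S1.5]{P2} there is $\kappa_0>0$ such that every three dimensional $\kappa$-solution, other than a non-trivial quotient of the round sphere, is a $\kappa_0$-solution. Let $\mathcal K$ be the class of pointed products $(N\times\RR^2,o)$, where $N$ is a time slice of a three dimensional $\kappa_0$-solution and $R(o)=1$. This class is compact in the pointed smooth topology \cite[\S11.7]{P1}.

\begin{definition}
A point $(p,t)$ of a five dimensional Ricci flow is $\varepsilon$-canonical if $R(p,t)>0$ and $(M,R(p,t)g(t),p)$ is $\varepsilon$-close in $C^{[1/\varepsilon]}$, on a ball of radius $1/\varepsilon$, to an element of $\mathcal K$.
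\end{definition}

We always take $\varepsilon$ so small that, at such a point,
\begin{equation}\label{eq:can}
|\riem|\leq CR,\qquad|\nabla R^{-1/2}|+|\partial_tR^{-1}|\leq C,\qquad\mathrm{inj}\geq C^{-1}R^{-1/2},
\end{equation}
with $C$ universal. By Hamilton's Harnack inequality for $\kappa$-solutions, we also have $\partial_tR\geq-o(1)R^2$ there, as $\varepsilon\to0$.

\begin{lemma}\label{lem:BK}
For every $\eta>0$ there are $D<+\infty$ and $\varepsilon_0>0$ with the following property. Consider a compact five dimensional Ricci flow on $[-D,0]$ in which every point with $R\geq\varepsilon_0$ is $\varepsilon_0$-canonical, and let $R(p,0)=1$. Then $R$ and $R^{-1}$ are positive and bounded by $C(\eta)$ on $\mathcal P=B(p,0,D)\times[-D,0]$. Moreover, every solution of \eqref{eq:lich} on $\mathcal P$ with $|H|\leq2R^{1+\eta}$ satisfies $|H|(p,0)<1$.
\end{lemma}
\begin{proof}
For fixed $D$ and small $\varepsilon_0$, the first assertion holds at time $0$ by the compactness of $\mathcal K$. It extends backwards along worldlines because $-o(1)R^2\leq\partial_tR\leq CR^2$.

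Suppose the second assertion fails along a sequence with $D\to+\infty$ and $\varepsilon_0\to0$. A subsequence of the flows converges to an ancient flow with $R>0$ and $\partial_tR\geq0$, which satisfies \eqref{eq:AC} and \eqref{eq:can} everywhere. Its final slice lies in $\mathcal K$, so it is complete with bounded curvature. It carries a solution $H\not\equiv0$ of \eqref{eq:lich} with $|H|\leq2R^{1+\eta}$.

Hence $S=\sup|H|/R$ is positive and finite. Along a sequence of points at which $|H|/R\to S$, the scalar curvature is bounded away from zero. Passing to a pointed limit at these points, we may assume that $S$ is attained. By the strong maximum principle $|H|=SR$ at all earlier times, so $R^\eta\geq S/2$ there. This is impossible on an ancient flow, since $\Box R\geq\frac25R^2$.
\end{proof}

\subsection{Symmetric flows}
Let $SO(3)$ act on $\Sp^3$ by rotations fixing two poles, and trivially on the flat torus $\TT^2=\RR^2/(10\mathbb Z)^2$. We call a tensor on $\Sp^3$ or $\Sp^3\times\TT^2$ \emph{rotationally symmetric} if it is invariant. Away from the fixed points, such a metric has the form $g_B+\psi^2g_{\Sp^2}$. The planes tangent to the orbits have sectional curvature $K=(1-|\nabla\psi|^2)/\psi^2$. Along a Ricci flow we define the smooth functions
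$$u=\tfrac12\psi^2,\qquad\Theta=t+u.$$
The Ricci flow equation gives $\partial_tu=\Delta_Bu-1$. It follows that
\begin{align}
\Box\Theta&=-2|\nabla\psi|^2=-|\nabla u|^2/u,\label{eq:Theta}\\
\Box|\nabla\psi|^2&=-2|\hess_B\psi|^2-2\langle\nabla\log\psi,\nabla|\nabla\psi|^2\rangle+2K|\nabla\psi|^2.\notag
\end{align}
Since $|\nabla\psi|=1$ at the fixed points, the condition $|\nabla\psi|\leq1$ is preserved. The next lemma shows that, up to exponentially small errors, local bounds for $\Theta$ are preserved as well.

\begin{lemma}\label{lem:barrier}
Consider a rotationally symmetric Ricci flow with $|\nabla\psi|\leq1$ on $[t_1,t_2]$, where $t_2\leq t_1+2\sigma$. Let $t_1<\Theta_\pm\leq t_1+2\sigma$, $\ell>0$ and $E=\exp\big((\phi_{q,t_1}-\ell)/\sqrt\sigma\big)$.
\begin{enumerate}
\item If $\Theta(\cdot,t_1)\leq\Theta_+$ on $B(q,t_1,\ell)$, then $\Theta\leq\Theta_++C\sigma E$ everywhere.
\item If $\Theta(\cdot,t_1)\geq\Theta_-$ on $B(q,t_1,\ell)$, then $\Theta\geq\Theta_--C\sigma^5(\Theta_--t)^{-4}E$ whenever $t<\Theta_-$.
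\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $t_1=0$ and $\sigma=1$. Then $|\nabla E|\leq E$ and $\Box E\geq-E$. Since $\psi$ is $1$-Lipschitz, $\Theta\leq\Theta_++CE$ at time $0$. Assertion 1 follows from $\Box\Theta\leq0\leq\Box(e^tE)$.

For Assertion 2, let $F=33(\Theta_--t)^{-4}e^{2t}E$. Then $u>\Theta_--t-F$ at time $0$. At a first point of equality we have $|\nabla u|\leq F$ and, by \eqref{eq:Theta},
$$\frac{4F}{\Theta_--t}+F\leq\Box F\leq2|\nabla\psi|^2.$$
If $F\geq(\Theta_--t)/2$, this contradicts $|\nabla\psi|\leq1$. Otherwise $u>F$, so $2|\nabla\psi|^2=|\nabla u|^2/u<F$, which is again a contradiction.
\end{proof}

\section{A degenerate neckpinch of high order}\label{sec:neck}

For the rest of the paper we fix
$$m=2001,\qquad\gamma=10/m,$$
and we write $\tau=|t|$ when $t<0$. In this section we consider flows $ds^2+\psi^2g_{\Sp^2}$ on $\Sp^3$ that are also invariant under reflection in the equator. We work on one hemisphere, with $s$ increasing from the pole to the equator, and extend all functions and sets by reflection. The radial planes have curvature $L=-\psi_{ss}/\psi$, and $R=2K+4L$. Along worldlines, $\partial_t\Theta=\Theta_{ss}$ and $\partial_t\,ds=-2L\,ds$.

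Let $x$ be the signed distance at time $t$ from a fixed orbit, increasing with $s$. In the coordinates $(x,t)$,
\begin{equation}\label{eq:1d}
\Theta_t-\Theta_{xx}=-J\Theta_x,\qquad J=-2\int_0^xL\,dx=\int_0^x\Big(\frac{\Theta_{xx}}{u}-\frac{\Theta_x^2}{2u^2}\Big)dx.
\end{equation}

\begin{proposition}\label{prop:neck}
There are such a flow $(\Sp^3,\bar g(t))_{t\in[t_0,0)}$, with $R>0$ and $K>0$, and a constant $\omega>0$ with the following properties.
\begin{enumerate}
\item We have $|\riem|\leq C\tau^{-20}$, $\psi_s>0$ for $x\leq-\tau^{1/3}$, and
\begin{equation}\label{eq:geom}
|\psi_s|\leq1,\qquad|\nabla^k\riem|\leq C_k\psi^{-2-k}\quad(k\geq0).
\end{equation}
\item For $|x|\leq4\tau^\gamma$,
\begin{align}
|\partial_x^k\Theta|&\leq C_k\tau^{10-k/2}&&(k\geq0),\label{eq:crude}\\
|\partial_x^k(\Theta-\omega x^m)|&\leq C(|x|+\tau^{1/3})^{m-k+1/2}&&(0\leq k\leq4).\label{eq:fine}
\end{align}
\item For small $r>0$ let $V_r=\{x(\cdot,-r^6)\geq r/4\}\subset\Sp^3$. For every $t\in[-r^6,0)$, we have $\Theta(\cdot,t)\geq cr^m$ on the $cr$-neighbourhood of $V_r$ with respect to $\bar g(t)$.
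\end{enumerate}
\end{proposition}

Note that \eqref{eq:geom} gives $|\partial_t\psi^2|\leq C$. Hence $\psi$ is comparable to $\psi(p,t)$ on a parabolic neighbourhood of $(p,t)$ of size $c\psi(p,t)$.

\subsection{Two local estimates}

\begin{lemma}\label{lem:persist}
Given the constants in \eqref{eq:geom}, there is $\Lambda\geq4$ such that the following holds for small $\sigma>0$. Let $\Theta_0=t_1+\sigma$, $\sigma^m\leq\eta\leq\sigma/\Lambda$ and $\ell\geq\sigma^{1/3}$. Let $I$ be an interval of orbits which, at time $t_1$, has length $2\ell$ and satisfies $|\partial_s^k(\Theta-\Theta_0)|\leq\eta\sigma^{-k/2}$ for $k\leq3$. Let $I'$ be the concentric interval of length $3\ell/2$.

Then, as long as the flow exists and $\Theta_0-t\geq\Lambda\eta$, radial lengths in $I'$ change by a factor in $[0.9,1.1]$, and on $I'$
$$|\Theta-\Theta_0|\leq2\eta,\qquad|\partial_s^k(\Theta-\Theta_0)|\leq C_k\eta(\Theta_0-t)^{-k/2}\quad(k\leq2).$$
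The last estimate holds for all $k$ if $t\geq t_1+\sigma/2$, or if it holds on $I$ for all $k$ at time $t_1$.
\end{lemma}
\begin{proof}
Let $q$ lie on the middle orbit and $\phi=\phi_{q,t_1}$. On $\{\phi\leq0.9\ell\}$ we have $E\leq\exp(-\sigma^{-1/6}/10)$. So Lemma \ref{lem:barrier}, with $\Theta_\pm=\Theta_0\pm\eta$, gives $|\Theta-\Theta_0|\leq2\eta$ on this set. In particular $u$ is comparable to $\Theta_0-t$ there, and \eqref{eq:bern} gives
$$|\partial_t\phi|\leq C(\Theta_0-t)^{-1/2}+C(t-t_1)^{-1/2}.$$
Thus $\phi$ changes by at most $C\sqrt\sigma\ll\ell$ along a worldline in this set, and the worldlines through $I'$ stay in $\{\phi\leq0.8\ell\}$. The derivative estimates follow from $\partial_t\Theta=\Theta_{ss}$ and \eqref{eq:geom}. They give $|L|\leq C\eta(\Theta_0-t)^{-2}$, whose time integral is at most $C/\Lambda$.
\end{proof}

\begin{lemma}\label{lem:heat}
Let $0<\kappa<1/2$ and $0<\tau_1<\sigma\leq1$. Let $v(x,t)$ be smooth on $\{|x|\leq2\tau^\kappa,\ \tau_1\leq\tau\leq\sigma\}$, vanish at $\tau=\sigma$, and satisfy
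$$|v|+|v_x|\leq C_1\tau^{-2},\qquad|\partial_x^j(v_t-v_{xx})|\leq C_1\tau^{(k-j)/2}\quad(0\leq j\leq k).$$
Then $|\partial_x^jv|\leq C(C_1,k,\kappa)\,\sigma$ for $|x|\leq\tau^\kappa$ and $0\leq j\leq k$.
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff supported in $(-2,2)$ and equal to $1$ on $[-\frac32,\frac32]$. We apply Duhamel's formula on $\RR$ to $\chi(x/\tau^\kappa)v$. The source $\chi\cdot(v_t-v_{xx})$ is bounded in $C^k$. At time $-\tau'$ the remaining source is bounded by a power of $\tau'$ and is supported in $|x|\geq\frac32\tau'^\kappa$. Its contribution to $\partial_x^jv$ at any later point with $|x|\leq\tau^\kappa$ is at most $C\tau'^{-C}\exp(-c\tau'^{2\kappa-1})\leq C$. It remains to integrate in $\tau'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:neck}}\

\noindent\textit{1. Initial data.} Let $A^2=8(m!+1)$, let $\tau_0$ be small and $\ell_0=\tau_0^{1/3}$. Let $\chi$ be a cutoff supported in $(-11,11)$ and equal to $1$ on $[-10,10]$. For $\lambda\in[-1,1]^m$ and $|x|\leq12\ell_0$ we set
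$$\Theta(x,-\tau_0)=x^m+\chi(x/\ell_0)\sum_{j=0}^{m-1}\lambda_j(A\sqrt{\tau_0})^{m-j}\frac{x^j}{j!}.$$
To the right we continue $\Theta$ as $\ell_0^m$ times a fixed non-decreasing function of $x/\ell_0$, constant for $x\geq13\ell_0$. We place the equator at $x=14\ell_0$.

At $x=-12\ell_0$ we have $\psi_s>0$ and $0<L<K$. To the left we continue $\psi$ by prescribing the ratio $L/K\in(0,1]$, which is an ODE for $\psi$. We let this ratio rise to $1$ over a length $\sqrt{\tau_0}/10$. From there on the metric is round, and it closes up smoothly at the pole.

These metrics satisfy $R>0$, $L\leq K$, $\psi^2\leq3\tau_0$ and $|\nabla^k\riem|\leq C_k\tau_0^{-1-k/2}$. Also $\psi_s>0$ for $x\leq-\ell_0$, and $\Theta>0$ for $x\geq\ell_0$. The function $K-L$ vanishes at the poles and satisfies (compare \cite{AK})
$$\Box(K-L)=(2K-6\psi_s^2/\psi^2)(K-L).$$
So $R>0$ and $L\leq K$ are preserved. Hence $K>0$ and $|L|\leq K\leq\psi^{-2}$. By Shi's estimates, \eqref{eq:geom} holds with constants independent of $\tau_0$ and $\lambda$.

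\smallskip
\noindent\textit{2. Trapped flows.} Let $\mu_j(t)=(A\sqrt\tau)^{j-m}\partial_x^j\Theta(0,t)$ for $0\leq j<m$, so that $\mu_j(-\tau_0)=\lambda_j$. We say that a flow is trapped on $[-\tau_0,t_1]$ if it is smooth there and satisfies
\begin{itemize}
\item[(T1)] $|\partial_x^k(\Theta-x^m)|\leq1$ for $|x|\leq\tau^{1/3}$ and $k=m,m+1,m+2$,
\item[(T2)] $|\mu_j|\leq1$ for $0\leq j<m$.
\end{itemize}
By Taylor's theorem, a trapped flow has $|\partial_x^k\Theta|\leq C\tau^{(m-k)/3}$ for $|x|\leq\tau^{1/3}$ and $k\leq3$. At $x=\pm\tau^{1/3}$ it has $\pm\Theta>0$ and $\Theta_x\geq c\tau^{(m-1)/3}$.

We apply Lemma \ref{lem:persist} with $\Theta_0=0$. If $64\tau\leq\tau_0$ we take $\sigma=64\tau$ and $\ell=\sigma^{1/3}$; otherwise we take $\sigma=\tau_0$ and $\ell=10\ell_0$. For $|x|\leq2\tau^{1/3}$ and all $k$, this gives
\begin{equation}\label{eq:trap}
|\partial_x^k\Theta|\leq C_k\tau^{m/3-k/2},\qquad|\partial_x^k(J\Theta_x)|\leq C_k\tau^{2m/3-(5+k)/2}.
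\end{equation}
Let $\Theta_\lambda$ be the polynomial solution of the heat equation that agrees with $\Theta$ near $x=0$ at time $-\tau_0$. It is monic of degree $m$ in $x$. By \eqref{eq:1d} and \eqref{eq:trap}, Lemma \ref{lem:heat} applies to $\Theta-\Theta_\lambda$ with $\kappa=1/3$ and $k=m+2$. So (T1) holds with $C\tau_0\leq1/2$ in place of $1$.

\smallskip
\noindent\textit{3. Trapped flows stay smooth.} For $|x|\leq\tau^{1/3}$ we have $u\geq\tau/2$. For $x\geq\tau^{1/3}$ the minimum principle gives $\Theta>0$, so $u>\tau$. In both regions the curvature is at most $C/\tau$.

On $\{x\leq-\tau^{1/3}\}$ consider $W=K/\psi_s^2$. From $\partial_t\psi_s=\psi_{sss}+K\psi_s$ and $\partial_t\psi^2=(\psi^2)_{ss}-2$ we compute, along worldlines,
$$\partial_tW=W_{ss}+4\frac{\psi_s}{\psi}W_s-\frac32\psi_s^2(\psi W_s+2\psi_sW)^2.$$
The right-hand side is non-positive at an interior maximum, including a maximum at the pole. On the boundary, $W\leq\Theta_x^{-2}$. So $W$ is bounded as long as $\tau$ is bounded below. Since $\psi_s^{-2}=1+\psi^2W$ and $K\leq W$, the condition $\psi_s>0$ persists and the curvature stays bounded.

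\smallskip
\noindent\textit{4. A flow that is trapped for all $t<0$.} Differentiating \eqref{eq:1d} $j$ times at $x=0$, and using (T1), (T2) and \eqref{eq:trap}, we obtain
$$\Big|\tau\mu_j'-\frac{m-j}{2}\mu_j\Big|\leq\frac{m!+1}{A^2}+C\tau^{m/6-3/2}\leq\frac14.$$
So $|\mu_j|$ is strictly increasing whenever it equals $1$.

Suppose that every flow in the family ceases to be trapped at some time $t(\lambda)<0$. By Steps 2 and 3, $t(\lambda)$ is the first time at which $\max_j|\mu_j|=1$. Since this value is crossed transversally, $t(\lambda)$ is continuous. Then $\lambda\mapsto(\mu_j(t(\lambda)))_j$ is a retraction of $[-1,1]^m$ onto its boundary, which is impossible. We let $\bar g$ be a flow that is trapped for all $t<0$.

\smallskip
\noindent\textit{5. Asymptotics.} The function $\partial_x^m\Theta(0,t)$ has bounded derivative, so it equals $m!\,\omega+O(\tau)$ for some $\omega>0$. Fix $(x_0,t)$ with $|x_0|\leq4\tau^\gamma$ and $\tau$ small. Let $\rho=|x_0|+\tau^{1/3}$ and $\sigma=(4\rho)^3$, and note that $\rho^m\leq C\tau^{10}$. Lemma \ref{lem:persist}, applied from time $-\sigma$ with $\Theta_0=0$ and $\eta=C\rho^m$, gives
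$$|\partial_x^k\Theta|\leq C_k\rho^m\tau^{-k/2}\qquad\text{on }\{|x|\leq2\rho\}\times[-\sigma,t].$$
This proves \eqref{eq:crude}. It also bounds the first four $x$-derivatives of $J\Theta_x$, and $J\Theta_x$ itself, by $C\rho^{2m}\tau^{-9/2}\leq C\rho^{m+1}$ on the same set.

At time $-\sigma$, Taylor's theorem gives $|\partial_x^k(\Theta-\omega x^m)|\leq C\rho^{m-k+1/2}$ for $|x|\leq2\rho$ and $k\leq4$. We cut $\Theta$ off between $|x|=\frac32\rho$ and $|x|=2\rho$ and use Duhamel's formula from time $-\sigma$. The cutoff terms contribute at most $C\rho^{-C}e^{-c/\rho}$ at $x_0$. The heat flow changes the $k$-th derivative of the truncated function $\omega x^m$ by at most $C\sigma\rho^{m-k-2}\leq C\rho^{m-k+1}$. This proves \eqref{eq:fine}.

For small $\tau$ we now know that $\Theta_x\geq c\tau^{10}$ at $x=-\tau^\gamma$ and $\Theta\geq c\tau^{10}$ at $x=\tau^\gamma$. Repeating Step 3 with these boundaries gives $|\riem|\leq C\tau^{-20}$, and $\Theta\geq c\tau^{10}$ for $x\geq\tau^\gamma$. Assertions 1 and 2 follow if $t_0$ is close enough to $0$.

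For Assertion 3, apply Lemma \ref{lem:persist} at time $-r^6$ to $I=\{|x-r/4|\leq\theta r\}$, with $\Theta_0=\omega(r/4)^m$ and $\eta=\Theta_0/\Lambda$. By \eqref{eq:fine} its hypotheses hold for a small fixed $\theta$ and all small $r$. Thus, for all later $t<0$, lengths in $I'$ are almost unchanged and $\Theta\geq\Theta_0/2$ on $I'$. To the right of $I'$ we have $\Theta\geq cr^m$ at time $-r^6$, and this persists by the minimum principle.\qed

\subsection{Two linearized solutions}

\begin{lemma}\label{lem:lin}
After moving $t_0$ closer to $0$, there are solutions $h_0,h_1$ of \eqref{eq:lich} on $(\Sp^3,\bar g(t))_{t\in[t_0,0)}$, with the symmetries of $\bar g$, such that $|h_i|\leq CR$ and the following holds. Write $h_i=\alpha_i\,dx^2+2v_i\,g_{\Sp^2}$. For $|x|\leq\tau^\gamma$, the functions $\alpha_i,v_i$ and their first four $x$-derivatives are bounded, and
$$v_0=1+O(\tau),\qquad v_1=x+O(x^2+\tau),\qquad\partial_xv_1=1+O(|x|+\tau).$$
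\end{lemma}
\begin{proof}
The bound $|h_i|\leq CR$ is automatic by \eqref{eq:AC2}. We take $h_0=2\ric$. Then $\alpha_0=4L$ and $v_0=1-\Theta_{xx}$, so the claims for $h_0$ follow from \eqref{eq:crude}.

For $h=\alpha\,dx^2+2v\,g_{\Sp^2}$, equation \eqref{eq:lich} reads
\begin{align*}
\Box\alpha&=4Lv/u-4(\psi_s/\psi)^2(\alpha-v/u),\\
\Box v&=2uL\alpha+\psi_s^2(\alpha-4v/u)-2\Theta_x\,\partial_x(v/u),
\end{align*}
where $\Box=\partial_t-\partial_x^2+(J-2\psi_s/\psi)\partial_x$ in the coordinates $(x,t)$. We solve it from a time $-\sigma$, with $\alpha=0$ and $v=x\chi(x/\sigma^\gamma)$. Here $\chi$ is supported in $(-4,4)$ and equals $1$ on $[-3,3]$.

By \eqref{eq:AC2}, $|h|\leq CR$ with $C$ independent of $\sigma$. Hence $|\nabla^jh|\leq C_j\tau^{-1-j/2}$ for $|x|\leq2\tau^\gamma$. By \eqref{eq:crude}, the functions $L$, $J$, $\psi_s/\psi$ and $\Theta_x$ are $O(\tau^8)$ there, and each derivative costs a factor $\tau^{-1/2}$. So $\partial_x^j(\alpha_t-\alpha_{xx})$ and $\partial_x^j(v_t-v_{xx})$ are $O(\tau^{6-j/2})$. Lemma \ref{lem:heat} now gives
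$$|\partial_x^j\alpha|+|\partial_x^j(v-x)|\leq C\sigma\qquad\text{for }|x|\leq\tau^\gamma,\ j\leq6.$$
In particular $v_t$ and $v_{xt}$ are bounded. Thus $v(0,t)=b_1+O(\tau)$ and $v_x(0,t)=a_1+O(\tau)$, where $a_1\geq1/2$ if $\sigma$ is small. We fix such a $\sigma$, and set $t_0=-\sigma$ and $h_1=(h-b_1h_0)/a_1$.
\end{proof}

\section{Splitting maps along a front}\label{sec:front}

In this section and the next, $M=\Sp^3\times\TT^2$. The following proposition improves an a priori canonical neighbourhood assumption, and bounds the curvature, in the future of a neck of almost constant slope.

\begin{proposition}\label{prop:front}
For every $\beta\in(0,1)$ there is $\varepsilon_0>0$ such that the following holds if $0<\varepsilon\leq\varepsilon_0$ and $0<\delta\leq\delta_0(\beta,\varepsilon)$. Let $(M,g(t))_{t\in[-1,t_2]}$, $0\leq t_2\leq2$, be a rotationally symmetric Ricci flow with $R>0$, in which every point with $R\geq1/2$ is $\varepsilon$-canonical.

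Let $\ell=\delta^{-\beta}$ and $c\in\RR^3$. Suppose that $(M,g(0))$ contains an invariant region $(B^3_{30\ell}(0)\times\Sp^2,\ g_B+2u\,g_{\Sp^2})$ on which
\begin{equation}\label{eq:hyp}
\|g_B-g_{\RR^3}\|_{C^4}+\|du-c\|_{C^3}\leq\delta^{1+\beta},\qquad|u-1|\leq\delta^\beta.
\end{equation}
Let $q\in\{0\}\times\Sp^2$ and $\phi=\phi_{q,0}$, a function on $M\times[0,t_2]$. Assume that either
\begin{itemize}
\item[(a)] $|c|=\delta$, or
\item[(b)] $c=0$, and $u\geq\delta$ on $\{\phi\leq\ell/2\}$.
\end{itemize}
Then every point of $\{\phi\leq\ell/8\}$ is $\varepsilon/2$-canonical and has $R\leq C(\beta)\delta^{-2}$.
\end{proposition}
\begin{proof}
Let $\eta=\beta/6$, and take $D,\varepsilon_0$ from Lemma \ref{lem:BK}. The constants below depend only on $\beta$.

At time $0$ we have $0.9\leq R\leq1.1$ on $B(q,0,10\ell)$. By the maximum principle $R\geq0.9(1-\phi/(10\ell))$, so $R\geq0.8$ on $U=\{\phi\leq\ell\}$. By \eqref{eq:can}, each point with $t\geq0$ and $R\geq0.8$ has a parabolic neighbourhood of size $C^{-1}R^{-1/2}$ on which the curvature is comparable to its value at that point. At such points
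\begin{equation}\label{eq:loc}
|\nabla^k\riem|\leq C_kR^{1+k/2},\qquad|\partial_t\phi|\leq C(R^{1/2}+t^{-1/2}).
\end{equation}
We also note that, by the minimum principle for $\phi$, every connected component of a sublevel set $\{\phi<s\}$ meets $\{t=0\}$.

Cut off the three coordinates of the base between the radii $15\ell$ and $30\ell$, and evolve them by the heat equation. This gives invariant functions $y^a$ with $|\nabla y^a|\leq C$. We define
$$H^a=\hess y^a-c^a\ric,\qquad G^{ab}=\langle\nabla y^a,\nabla y^b\rangle+c^ac^bR-\delta^{ab}.$$
Each $H^a$ solves \eqref{eq:lich}. For an invariant function,
\begin{equation}\label{eq:hess}
\hess y^a=\hess_By^a+\langle\nabla y^a,\nabla u\rangle g_{\Sp^2}.
\end{equation}
On $B(q,0,10\ell)$ at time $0$ we have $\ric=g_{\Sp^2}+O(\delta)$ in $C^1$. So \eqref{eq:hyp} gives
\begin{equation}\label{eq:init}
|H^a|+|\nabla H^a|\leq C\delta^{1+\beta},\qquad|G^{ab}|\leq C\delta
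\end{equation}
there. Local estimates then give, on $U$,
\begin{equation}\label{eq:rough}
|\hess y^a|\leq CR^{1/2},\qquad|H^a|\leq CR.
\end{equation}

\smallskip
\noindent\textit{1. A weighted Hessian estimate.} We claim that
\begin{equation}\label{eq:H1}
|H^a|\leq C\delta^{1+\beta}R^{1+\eta}\qquad\text{on }\{\phi\leq\ell/2\}.
\end{equation}
Let $Z=e^{Bt}(\delta^{1+\beta}+e^{\phi-\ell})$, where $B$ is a large constant. Then $|\nabla\log Z|\leq1$ and $\Box\log Z\geq B-1$. It suffices to bound $f=|H^a|/(ZR^{1+\eta})$ on $U$. Suppose that $f$ attains a positive maximum over $U$ at $(p,t)$. If $t=0$ or $\phi(p,t)\geq\ell-1$, then $f\leq C$ by \eqref{eq:init} and \eqref{eq:rough}. We exclude the remaining cases.

Suppose first that $R(p,t)\geq D'$, where $D'$ is a large constant chosen independently of $B$. After rescaling by $R(p,t)$, Lemma \ref{lem:BK} applies; let $\mathcal P$ be the neighbourhood it provides. By \eqref{eq:loc}, $\phi$ varies by at most $C/\sqrt{D'}$ on $\mathcal P\cap\{t\geq0\}$. The set $\mathcal P$ cannot reach time $0$, because $R\geq D'/C$ on $\mathcal P$, while $R\leq1.1$ on $U\cap\{t=0\}$. Hence $\mathcal P\subset U$ and $Z\leq2Z(p,t)$ on $\mathcal P$. A constant multiple of $H^a$ now contradicts Lemma \ref{lem:BK}.

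Suppose next that $R(p,t)\leq D'$. At the maximum,
$$\nabla\log|H^a|=\nabla\log Z+(1+\eta)\nabla\log R,$$
which is bounded by $C(D')$. We also have $\Box\log|H^a|\leq CR+|\nabla\log|H^a||^2$ and $\Box\log R\geq0$. Therefore $0\leq\Box\log f\leq C(D')-B$, which is false for large $B$. This proves \eqref{eq:H1}.

\smallskip
\noindent\textit{2. Removing the weight.} We claim that
\begin{equation}\label{eq:H2}
|H^a|\leq C\delta^{1+\beta/2}R,\qquad|c|^2R\leq C\qquad\text{on }\{\phi<\ell/2\}.
\end{equation}
Where $R\leq\delta^{-3}$, the first inequality follows from \eqref{eq:H1}. In case (b) it also holds where $R\geq\delta^{-3}$, since there $|H^a|\leq CR^{1/2}\leq C\delta^{3/2}R$.

In case (a), take the trace of $H^a$ at a point with $R\leq\delta^{-3}$. By \eqref{eq:rough} we get $\delta R\leq CR^{1/2}+C\delta^{1+\beta/2}R$, so $R\leq C\delta^{-2}$. Thus $R$ takes no value in $(C\delta^{-2},\delta^{-3}]$ on $\{\phi<\ell/2\}$. Every component of this set meets time $0$, so $R\leq C\delta^{-2}$ throughout. This proves \eqref{eq:H2}.

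\smallskip
\noindent\textit{3. The gradients.} Since $\Box R=2|\ric|^2$,
$$\Box G^{ab}=-2\langle H^a,H^b\rangle-2c^a\langle\ric,H^b\rangle-2c^b\langle\ric,H^a\rangle.$$
By \eqref{eq:H2}, the functions $\pm G^{ab}-C\delta^{2+\beta/2}R$ are subsolutions of the heat equation on $\{\phi<\ell/2\}$, and they are bounded above by $C$. Comparing them with $C\delta+Ce^{t+\phi-\ell/2}$ gives
\begin{equation}\label{eq:G}
|G^{ab}|\leq C\delta+C\delta^{2+\beta/2}R\qquad\text{on }\{\phi\leq\ell/4\}.
\end{equation}

\smallskip
\noindent\textit{4. Points away from the front.} By \eqref{eq:H2}, \eqref{eq:init} and local estimates for \eqref{eq:lich}, on $\{\phi\leq\ell/4\}$ we have
$$|\hess y^a|\leq C\delta R,\qquad|\nabla\hess y^a|\leq C\delta R^{3/2}.$$
Consider a point of this set with $\delta^2R\leq c_1$, where $c_1$ is a small constant. By \eqref{eq:G}, the three vectors $\nabla y^a$ are almost orthonormal. So the point is not fixed by $SO(3)$, because at a fixed point the invariant vectors span only a plane. The $\nabla y^a$ therefore span the normal space of the orbit.

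Now \eqref{eq:hess} gives $|\nabla\psi|/\psi\leq C\delta R$. The Ricci identity bounds by $C\delta R^{3/2}$ every component of $\riem$ with an argument normal to the orbit. Hence $R=1/u+O(\delta R^{3/2})$, and so
\begin{equation}\label{eq:cyl}
|uR-1|+|\nabla\psi|\leq C\delta R^{1/2}.
\end{equation}
In case (b) this gives $R\leq2/\delta$ at every such point. By the connectedness argument of Step 2, we conclude in that case that $R\leq2/\delta$ on all of $\{\phi<\ell/4\}$. This proves the curvature bound in both cases.

\smallskip
\noindent\textit{5. Improvement.} Suppose that there is a sequence of flows as in the statement, with $\delta_i\to0$, and points $(p_i,t_i)\in\{\phi_i\leq\ell_i/8\}$ that are not $\varepsilon/2$-canonical. Let $R_i=R(p_i,t_i)$. We may assume that $\delta_iR_i^{1/2}\to s\in[0,+\infty)$. We rescale the metrics $g_i(t_i)$ by $R_i$, and replace $y^a$ by $R_i^{1/2}(y^a-y^a(p_i,t_i))$. Any ball of fixed radius about $p_i$ eventually lies in $\{\phi_i<\ell_i/4\}$.

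Suppose that $s=0$. Integrating \eqref{eq:cyl} along geodesics from $p_i$ shows that $\psi/\psi(p_i)\to1$ and $R/R_i\to1$ on these balls. By \eqref{eq:can} and \eqref{eq:loc}, a subsequence converges smoothly to a complete limit. This limit has $R\equiv1$ and three parallel orthonormal gradient fields, so it is $\Sp^2\times\RR^3\in\mathcal K$.

Suppose that $s>0$. Then we are in case (a), and after a rotation $c=(\delta_i,0,0)$. The rescaled curvature is uniformly bounded by \eqref{eq:H2}, so a subsequence again converges to a complete limit. By \eqref{eq:H2} and \eqref{eq:G}, on this limit $\nabla y^2,\nabla y^3$ are parallel and orthonormal, and $\hess y^1=s\ric$. So the limit is $N\times\RR^2$, where $N$ is a non-flat steady gradient soliton with bounded curvature. By the Hamilton--Ivey estimate $N$ has non-negative curvature, and by \eqref{eq:can} it is non-collapsed at all scales. Thus it is a $\kappa$-solution, and the limit lies in $\mathcal K$.

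In both cases $(p_i,t_i)$ is $\varepsilon/2$-canonical for large $i$, a contradiction.
\end{proof}

\section{Perturbations of the product flow}\label{sec:perturb}

Let $\hat g(t)=\bar g(t)+g_{\TT^2}$ on $M$, for $t\in[t_0,0)$. Given trigonometric polynomials $a,b$ on $\TT^2$, we define
$$P(X,y)=\omega X^m+a(y)X+b(y)\qquad\text{on }\RR\times\TT^2.$$

\begin{theorem}\label{thm:perturb}
There is $t_+>0$, independent of $a,b$, with the following property. For small $w>0$ there are maximal Ricci flows $(M,g_w(t))_{t\in[t_0,T_w)}$ such that $g_w(t_0)\to\hat g(t_0)$ smoothly as $w\to0$. For $|t|\leq w^6$, $t<T_w$, there are continuous maps $\Pi_t:M\to\RR\times\TT^2$ whose $\TT^2$ component is $3$-Lipschitz with respect to $g_w(t)$. They satisfy the following.
\begin{enumerate}
\item If $P$ has no critical points, then $T_w>t_+$ for small $w$. If all critical values of $P$ are positive, then $T_w>0$ for small $w$.
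\item Let $\mathcal C\subset\RR\times\TT^2$ be compact and $\theta>0$. If $w$ is small, then for all $t$ as above
$$\mathcal C\cap\{P\geq w^{-m}t+\theta\}\ \subset\ \mathcal C\cap\Pi_t(M)\ \subset\ \{P\geq w^{-m}t-\theta\}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\beta=1/(4m)$, and let $\varepsilon=\varepsilon_0(\beta)$ be given by Proposition \ref{prop:front}. We will choose a small $r_0>0$, then a small $t_+\in(0,r_0^6)$, both depending only on $\bar g$. Finally we take $w$ small depending on all the data.

Set $R_0=r_0^{-6}/2$. Perelman's canonical neighbourhood theorem \cite[\S12.1]{P1} says that all points of $\bar g$ with sufficiently large scalar curvature are modelled on $\kappa$-solutions. So, if $r_0$ is small, every point of $\hat g$ with $R\geq R_0/2$ is $\varepsilon/2$-canonical. Since $R\geq c>0$, it also follows that $\hat g$ has bounded geometry at the scale $R^{-1/2}$ everywhere.

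\smallskip
\noindent\textit{1. The flow up to time $-w^6$.} Let $a(y,t)$ and $b(y,t)$ be the solutions of the heat equation on $\TT^2$ that equal $a$ and $b$ at $t=0$. They exist for all $t$, because $a,b$ are trigonometric polynomials. Then
$$h_{\rm lin}=w^{m-1}a(y,t)\,h_1+w^mb(y,t)\,h_0$$
solves \eqref{eq:lich} on $\hat g$. Let $\hat g+h$ be the Ricci--DeTurck flow with background $\hat g(t)$ and $h(t_0)=h_{\rm lin}(t_0)$. While $h$ is small, it satisfies
$$\partial_th=\Delta_Lh+Q,\qquad Q=\nabla h*\nabla h+h*\nabla^2h+\riem*h*h,$$
with coefficients that are smooth functions of $h$; see \cite[Appendix A]{BK}.

As long as $t\leq-w^6$ and $|h|\leq w^{1800}$, local estimates give $|\nabla^jh|\leq C_jw^{1800}R^{j/2}$. Hence $|Q|\leq Cw^{3600}R$. Since $R\leq Cw^{-120}$, estimate \eqref{eq:AC2} and Lemma \ref{lem:lin} yield
$$|h-h_{\rm lin}|\leq Cw^{3480},\qquad|h_{\rm lin}|\leq Cw^{1880}.$$
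This improves the assumed bound on $h$. So the solution exists up to time $-w^6$, and by local estimates
\begin{equation}\label{eq:dt}
|\nabla^jh|\leq C_jw^{1800}R^{j/2},\qquad|\nabla^j(h-h_{\rm lin})|\leq C_jw^{3480}R^{j/2}.
\end{equation}

Let $g_w$ be the maximal Ricci flow starting from $(\hat g+h)(t_0)$. It has the rotation and reflection symmetries of $\hat g$. For small $w$ it has $R>0$ and $K>0$ initially, hence $R>0$ and $|\nabla\psi|\leq1$ at all times. From now on $u$ and $\Theta$ refer to $g_w$.

For $t\leq-w^6$, the metric $g_w(t)$ is the pullback of $(\hat g+h)(t)$ by an equivariant diffeomorphism. We use these diffeomorphisms to regard $x$ and $y$ as $2$-Lipschitz maps on $(M,g_w(t))$. As $w\to0$, they converge to the identity and $g_w\to\hat g$, smoothly on compact subintervals of $[t_0,0)$. By \eqref{eq:dt}, every point of $g_w$ with $t\leq-w^6$ and $R\geq R_0$ is $\varepsilon$-canonical.

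\smallskip
\noindent\textit{2. The regular region.} Let $V=V_{r_0}\times\TT^2$. By Proposition \ref{prop:neck}, the metrics $\hat g(t)$, $t\in[-r_0^6,0)$, have uniformly bounded geometry on the $cr_0$-neighbourhood of $V$. We apply pseudolocality and Shi's estimates to $g_w$ from time $-t_+$. For small $t_+$ and $w$, they bound the curvature and its derivatives on the $cr_0/2$-neighbourhood of $V$ for $|t|\leq t_+$, $t<T_w$. These bounds are independent of $t_+$ and $w$. So on that set $g_w(t)$ is as close as we like to $\hat g(-t_+)$, in any fixed $C^k$ norm.

The model neighbourhoods of points with $R\geq R_0/2$ have radius at most $C(\varepsilon)r_0^3\ll cr_0$. We may therefore assume that, on $V$ and for $|t|\leq t_+$, $t<T_w$,
\begin{equation}\label{eq:V}
|\riem|\leq C(r_0),\quad\Theta\geq c(r_0)>0,\quad\text{and points with }R\geq R_0\text{ are }\varepsilon\text{-canonical}.
\end{equation}

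\smallskip
\noindent\textit{3. The neck at time $-r^6$.} Let $r\in[w,r_0]$. Combining \eqref{eq:fine}, Lemma \ref{lem:lin} and \eqref{eq:dt}, we find that at time $-r^6$, in the coordinates $(x,y)$ and for $|x|\leq3r$,
\begin{equation}\label{eq:n1}
\|g_B-g_{\RR^3}\|_{C^4}\leq Cr^{m-1},\qquad|\partial^k\Theta|\leq Cr^{m-k}\quad(0\leq k\leq4),
\end{equation}
and
\begin{equation}\label{eq:n2}
\begin{aligned}
\Theta&=w^mP(x/w,y)+O(r^{m+1/2}),\\
\partial_x\Theta&=w^{m-1}P_X(x/w,y)+O(r^{m-1/2}),\\
\partial_y\Theta&=w^mP_y(x/w,y)+O(r^{m+1}).
\end{aligned}
\end{equation}
For $r=w$, the same estimates hold for $|x|\leq X_1w$ with any fixed $X_1$.

Here and in Step 4 the constants may depend on $a,b$, but this does not affect the choice of $r_0$. Indeed, if $r\leq\sqrt w$, then $r\to0$ as $w\to0$. If $r\geq\sqrt w$ and $w$ is small, then all terms that come from the perturbation are at most $r^{m+1}$, and the constants can be taken independent of $a,b$.

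Call $(q,r)$ \emph{admissible} if $r\in[w,r_0]$ and $r/2\leq|x(q,-r^6)|+w\leq2r$. For the rest of this step we assume one of the hypotheses of Assertion 1. We set $t_*=t_+$ if $P$ has no critical points, and $t_*=0$ otherwise.

\smallskip
\noindent\textbf{Claim.} Let $(q,r)$ be admissible. Restrict $g_w$ to $t\leq\min(t_*,r^6)$, rescale it by $r^{-6}$, and translate the time $-r^6$ to $0$. Then \eqref{eq:hyp} and one of the conditions (a), (b) of Proposition \ref{prop:front} hold at $q$, for some $\delta$ with $r^m\leq\delta\leq r^{m-6}$.

\smallskip
To prove the Claim, note that such a $\delta$ gives $r^{-1/5}\leq\ell\leq r^{-1/4}$. Let $z=(x(q)/w,y(q))$. Fix $X_0\geq1$ with $m\omega X_0^{m-1}\geq2\max|a|$. If $|x(q)|\geq X_0w$, then $|x(q)|\geq r/4$, and $|\partial_x\Theta(q)|\geq C^{-1}r^{m-1}$ by \eqref{eq:n2}. Otherwise $r\leq Cw$ and $z$ lies in a fixed compact set. Then either $|dP(z)|\geq C^{-1}$, or else $P$ has critical points and $P(z)\geq C^{-1}$. By \eqref{eq:n2}, we are left with two cases.

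In the first case, $|d\Theta(q)|\geq C^{-1}r^m$. We set $c=r^{-3}d\Theta(q)$ and $\delta=|c|$, so that $C^{-1}r^{m-3}\leq\delta\leq Cr^{m-4}$. After rescaling, \eqref{eq:n1} bounds the derivatives of $u$ of orders $2$ to $4$, and $\|g_B-g_{\RR^3}\|_{C^4}$, by $Cr^{m-2}\leq Cr\delta$. So the first expression in \eqref{eq:hyp} is at most $C\ell r\delta\leq Cr^{3/4}\delta\leq\delta^{1+\beta}$. Also $|u-1|\leq Cr^{m-6}$. Thus \eqref{eq:hyp} and (a) hold.

In the second case, $t_*=0$, $r\leq Cw$ and $P(z)\geq C^{-1}$. We set $c=0$ and $\delta=r^{m-11/2}$. The first expression in \eqref{eq:hyp} is now at most $Cr^{m-4}\leq\delta^{1+\beta}$. Before rescaling, $\Theta\geq C^{-1}r^m$ on $B(q,-r^6,\ell r^3)$. By Assertion 2 of Lemma \ref{lem:barrier}, half of this bound persists for $t\leq0$ on $\{\phi_{q,-r^6}\leq\ell r^3/2\}$. Since $u\geq\Theta$ for $t\leq0$, the rescaled flow has $u\geq C^{-1}r^{m-6}\geq\delta$ there. Thus (b) holds, and the Claim is proved.

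\smallskip
\noindent\textit{4. Covering.} Let $p\notin V$ and $t\in[-w^6,t_+]$, $t<T_w$. We show that there is an admissible $(q,r)$ with
\begin{equation}\label{eq:cover}
t\leq r^6,\qquad\phi_{q,-r^6}(p,t)\leq Cr^3.
\end{equation}
Let $r_-=\max(w^6,t)^{1/6}$. For $r\in[r_-,r_0]$, let $\zeta_r$ be the solution of the heat equation that equals $x$ at time $-r^6$, and let $q_r$ be a center of $(p,t)$ at that time. The function $\xi(r)=\zeta_r(p,t)$ is continuous, and $|\xi(r)-x(q_r)|\leq Cr^3$. By \eqref{eq:center} it suffices to find $r$ with $|\xi(r)|+w=r$. This follows from the intermediate value theorem and the next three inequalities.

First, $\xi(r_0)\leq r_0/2$. At time $-r_0^6$ we have $\zeta_{r_0}\leq r_0/3$ outside $V$. A point of $\partial V$ at a later time $t'\leq t_+$ has a parabolic neighbourhood of size $c\sqrt{|t'|}$ on which $|\riem|\leq C/|t'|$, with $c,C$ independent of $r_0$. This follows from Proposition \ref{prop:neck} for $t'\leq-t_+$, and from Step 2 for $|t'|\leq t_+$ if $t_+$ is small. By \eqref{eq:bern}, on $\partial V$
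$$|\partial_t\zeta_{r_0}|\leq C(t'+r_0^6)^{-1/2}+C|t'|^{-1/2}.$$
So $\zeta_{r_0}\leq r_0/3+Cr_0^3\leq r_0/2$ on $\partial V$, and the maximum principle applies on $M\setminus V$.

Second, $\xi(r_0)\geq-r_0/2$. Otherwise $B(q_{r_0},-r_0^6,r_0/20)$ lies in $\{x\leq-r_0/4\}$. There $\Theta\leq-cr_0^m$, by Assertions 1 and 2 of Proposition \ref{prop:neck}. Assertion 1 of Lemma \ref{lem:barrier} then gives
$$t\leq\Theta(p,t)\leq-cr_0^m+Ce^{-c/r_0^2}<-w^6,$$
which is false.

Third, $|\xi(r_-)|+w\geq r_-$. This is clear if $r_-=w$. If $t=r_-^6$ and $|\xi(r_-)|<r_-$, then $\Theta\leq Cr_-^m$ on $B(q_{r_-},-r_-^6,r_-/2)$ by \eqref{eq:n1}. The same lemma gives $r_-^6=t\leq\Theta(p,t)\leq Cr_-^m$, which is false.

\smallskip
\noindent\textit{5. Proof of Assertion 1.} For $t_2\in[-w^6,t_*]$, consider the statement that $t_2<T_w$ and that every point of $M\times[t_0,t_2]$ with $R\geq R_0$ is $\varepsilon$-canonical. It holds for $t_2=-w^6$, by Step 1.

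Suppose that it holds for some $t_2$. Since $R_0r^6\leq1/2$, the Claim shows that Proposition \ref{prop:front} applies at every admissible pair. By \eqref{eq:cover}, every point of $(M\setminus V)\times[-w^6,t_2]$ is therefore $\varepsilon/2$-canonical and has $R\leq w^{-3m}$. Together with \eqref{eq:V} and \eqref{eq:can}, this bounds the curvature of $g_w$ independently of $t_2$. Moreover, in a smooth compact flow with $R>0$, the $\varepsilon/2$-canonical points remain $\varepsilon$-canonical for a short uniform time. So the set of $t_2$ for which the statement holds is both open and closed in $[-w^6,t_*]$. Hence $T_w>t_*$.

\smallskip
\noindent\textit{6. Proof of Assertion 2.} Embed $\TT^2$ isometrically in $\RR^4$ as a product of two circles. Let $\zeta$ and $Y$ be the solutions of the heat equation that equal $x$ and $y\in\RR^4$ at time $-w^6$. They are $2$-Lipschitz. If $|t|\leq w^6$ and $q$ is a center of $(p,t)$ at time $-w^6$, then
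\begin{equation}\label{eq:Pi}
|\zeta(p,t)-x(q)|+|Y(p,t)-y(q)|\leq Cw^3.
\end{equation}
We set $\Pi_t=(\zeta/w,\pi\circ Y)(\cdot,t)$, where $\pi$ is the nearest point projection to $\TT^2$. The second component is $3$-Lipschitz.

Suppose that $z=\Pi_t(p)\in\mathcal C$. By \eqref{eq:Pi} and \eqref{eq:n2}, $\Theta=w^m(P(z)+o(1))$ on $B(q,-w^6,w^2)$, uniformly as $w\to0$. We apply Lemma \ref{lem:barrier} on this ball with $\sigma=w^6$, so that $E(p,t)\leq Ce^{-1/w}$. Its first assertion gives
\begin{equation}\label{eq:up}
t\leq\Theta(p,t)\leq w^m(P(z)+o(1)),
\end{equation}
which is the second inclusion. If $P(z)\geq w^{-m}t+\theta$, its second assertion gives $\Theta(p,t)>t$, so $p$ is not fixed by $SO(3)$. By \eqref{eq:up} and \eqref{eq:V}, $p$ does not lie on the equator either.

The maps $\Pi_t$ descend to the quotient $\mathcal B\cong[0,1]\times\TT^2$ of $M$ by the rotations and the reflection. The boundary of $\mathcal B$ comes from the fixed points and the equator. At time $-w^6$, the induced map is an embedding whose image contains $\mathcal C$ in its interior. Now let $z\in\mathcal C$ satisfy $P(z)\geq w^{-m}t+\theta$. We have just seen that $z\notin\Pi_{t'}(\partial\mathcal B)$ for all $t'\in[-w^6,t]$. So $\Pi_t$ has degree $\pm1$ over $z$, and $z\in\Pi_t(M)$.
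\end{proof}

\section{Spirals}\label{sec:spiral}

It remains to choose $a$ and $b$. Given a compact set $\mathcal C$, we say that a path in $\RR\times\TT^2$ \emph{stays above} a level $l$ if $P\geq l$ at each of its points that lie in $\mathcal C$.

\begin{lemma}\label{lem:spiral}
For every $D<+\infty$ there are trigonometric polynomials $a,b$, a compact set $\mathcal C$, a number $\theta>0$ and points $z_0,z_1\in\mathcal C$ with $P(z_i)\geq\theta$, with the following property. Every path from $z_0$ to $z_1$ that stays above $-\theta$ projects to a path of length at least $3D$ in $\TT^2$. In addition, we can arrange either one of the following.
\begin{enumerate}
\item $P$ has no critical points.
\item All critical values of $P$ are positive. There is $\theta_1>0$ such that $P(z_i)\geq\theta_1+\theta$, and no path from $z_0$ to $z_1$ stays above $\theta_1-\theta$.
\end{enumerate}
\end{lemma}
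\begin{proof}
For $e>0$, the function $\omega(X^m-me^{m-1}X)$ has exactly two critical points. One is a local maximum at $-e$, with value $\mu(e)=(m-1)\omega e^m$, which is also the maximum over $(-\infty,e]$. The other is a local minimum at $e$, with value $-\mu(e)$.

Fix $a_0\in C^\infty(\TT^2)$ with $|a_0|\leq1$, $a_0=-1$ for $|y|\leq1$, and $a_0>0$ for $|y|\geq2$. Fix $e_0>0$ so small that $m\omega e_0^m\max|\nabla a_0|<1$ and $\varrho:=\mu(e_0)/2<1/2$. Then fix an integer $N$ with $\pi\varrho(N-1)\geq3D$.

Let $(\rho,\alpha)$ be polar coordinates for $y$. Choose a smooth function $\vartheta(\rho)$ that equals $2\pi N$ for $\rho\leq\varrho/2$ and vanishes for $\rho\geq\varrho$. Let $F\in C^\infty(\TT^2)$ satisfy
$$F=\rho\cos(\alpha-\vartheta(\rho))\qquad\text{for }|y|\leq2.$$
On this disc $F$ is the composition of the coordinate $y_1$ with a diffeomorphism, so it has no critical points there.

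Let $y_0=(\varrho/4,0)$, and let $f\geq0$ be smooth and supported in $\{|y-y_0|<\varrho/8\}$. We take $f\equiv0$ for alternative 1, and $f(y_0)=3\varrho$ for alternative 2. Define $e(y)$ by $\mu(e(y))=2\varrho+f(y)/2$, and set
$$a=m\omega e(y)^{m-1}a_0,\qquad b=F-2\varrho+f/2.$$
For $|y|\leq1$, the derivative $P_X$ vanishes exactly at $X=\pm e(y)$, and
$$P(-e(y),y)=F+f,\qquad P(e(y),y)=F-4\varrho.$$
So the critical points of $P$ over this disc correspond to those of $F+f$. They lie over the support of $f$, and their values are at least $\varrho/8$. For $1\leq|y|\leq2$, the equation $P_X=0$ implies $|X|\leq e_0$, and then $|P_y|\geq1-m\omega e_0^m|\nabla a_0|>0$. For $|y|\geq2$ we have $P_X>0$. This proves the statements about critical points.

Choose $X_1>\max e$ so large that $\pm P(\pm X_1,\cdot)\geq10$. We set
$$\mathcal C=[-X_1,X_1]\times\TT^2,\quad z_0=(-e(y_0),y_0),\quad z_1=(X_1,y_0),\quad\theta=\varrho/10,\quad\theta_1=2\varrho.$$
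Since $P(z_0)=\varrho/4+f(y_0)$, the required lower bounds for $P(z_i)$ hold strictly.

Consider $\Omega=\{\rho\leq\varrho,\ -X_1\leq X\leq e(y)\}$. On $\Omega$ we have $P\leq F+f$. On its two faces $X=-X_1$ and $X=e(y)$ we have $P\leq-3\varrho$. So a path from $z_0$ to $z_1$ that stays above $-\varrho/4$ must first leave $\Omega$ through $\rho=\varrho$. It therefore contains a subpath in $\Omega$ that crosses the annulus $\varrho/2\leq\rho\leq\varrho$ and stays over it. Along this subpath $f=0$, and
$$-\varrho/4\leq P\leq F\leq\varrho.$$
The upper bound shows that the path does not stay above $3\varrho/2$. The lower bound gives $\cos(\alpha-\vartheta(\rho))\geq-1/2$, so $\alpha-\vartheta(\rho)$ changes by less than $2\pi$ along the subpath. Hence $\alpha$ changes by at least $2\pi(N-1)$, and the projection has length at least $\pi\varrho(N-1)\geq3D$.

Finally, we replace $a,b$ by trigonometric polynomials that are close to them in $C^1$. All the required inequalities hold with room to spare, and the critical points of $P$ stay in a compact set. So the conclusions persist.
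\end{proof}

Taking products with a flat torus, it suffices to prove the main theorems for $n=5$. We translate $t_0$ to $0$ at the end, so that $g_\infty=\hat g(t_0)$, $T=|t_0|$ and $T'=T+t_+$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Given $D$, choose $a,b$ as in alternative 1 of Lemma \ref{lem:spiral}. By Theorem \ref{thm:perturb}, for small $w$ the flow $g_w$ is smooth on $[t_0,t_+]$, and there are points $p_0,p_1\in M$ with $\Pi_0(p_i)=z_i$. The image under $\Pi_0$ of a minimizing $g_w(0)$-geodesic from $p_0$ to $p_1$ stays above $-\theta$. So its projection to $\TT^2$ has length at least $3D$. Since that component of $\Pi_0$ is $3$-Lipschitz, $d_{g_w(0)}(p_0,p_1)\geq D$. The theorem follows by taking $D=i$ and $w=w_i\to0$ sufficiently fast.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Given $D$, choose $a,b$ as in alternative 2 of Lemma \ref{lem:spiral}, and let $w$ be small. Then $g_w(t_0)$ lies in the given neighbourhood, and $T_w>0$ by Theorem \ref{thm:perturb}.

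Suppose that the flow were smooth at time $t=\theta_1w^m$. Then $\Pi_t(M)$ would contain $z_0$ and $z_1$, and the image of a path joining their preimages would stay above $\theta_1-\theta$. There is no such path. Hence $T_w\leq\theta_1w^m<1$.

For every $t\in[0,T_w)$ we now have $P(z_i)\geq w^{-m}t+\theta$. So $\Pi_t(M)$ contains $z_0$ and $z_1$, and the image of every path in $M$ stays above $-\theta$. As in the previous proof, $\diam_{g_w(t)}(M)\geq D$.
\end{proof}

\end{document}
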